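\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\jb}{\mathbf j}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\disc}{disc}

\title[Power loss in the decay of spherical averages]{Power loss in the decay of spherical averages in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

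\begin{abstract}
For every $2\le\alpha<3$, we construct $\alpha$-dimensional measures in $\R^3$ whose spherical Fourier averages decay more slowly, by a power, than those of the Knapp example. In $\R^4$, we show that the averages of a two-dimensional measure need not decay like $R^{-2+\varepsilon}$. Hence Mattila's decay criterion cannot reach Falconer's threshold in $\R^4$, and the uniform resolvent estimate fails there for Fefferman--Phong weights of exponent close to $1$. The examples come from a tensor-power construction in number fields of bounded root discriminant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent\textbf{Background.}
The Fourier transform of a fractal measure need not tend to zero at infinity, but its averages over large spheres do. Mattila \cite{Mattila} began the study of their rate of decay in 1987, in connection with distance sets.

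For a finite positive measure $\mu$ on $\R^d$ and $0<\alpha<d$, put
\[
 \widehat\mu(\xi)=\int e(-x\cdot\xi)\dd\mu(x),\qquad
 c_\alpha(\mu)=\sup_{x\in\R^d,\ r>0}\frac{\mu(B_r(x))}{r^\alpha},
\]
where $e(s)=e^{2\pi is}$. Let $\|\mu\|$ be the total mass of $\mu$, and let $\sigma$ be surface measure on $\Sph^{d-1}$. Define
\[
 \Cc_{d,\alpha}(R)=\sup_\mu\frac{1}{\|\mu\|\,c_\alpha(\mu)}
 \int_{\Sph^{d-1}}|\widehat\mu(R\omega)|^2\dd\sigma(\omega),
\]
the supremum being over nonzero $\mu$ supported in the closed unit ball with $c_\alpha(\mu)<\infty$. Mattila's problem is to find the \emph{decay exponent}
\[
 \beta_d(\alpha)=\sup\{\beta:\ \Cc_{d,\alpha}(R)\lesssim_{d,\alpha,\beta}R^{-\beta}\text{ for all }R\ge1\}.
\]

Mattila proved that $\beta_d(\alpha)=\alpha$ for $\alpha\le(d-1)/2$. For larger $\alpha$, the basic upper bound is
\begin{equation}\label{eq:knapp}
 \beta_d(\alpha)\le\min\Bigl\{\alpha,\frac{d-2+\alpha}{2}\Bigr\}\qquad(1\le\alpha<d).
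\end{equation}
The first term comes from a ball of radius $R^{-1}$ and the second from the Knapp example; see \cite{Sjolin,Du}. Wolff \cite{Wolff} proved that \eqref{eq:knapp} is an equality in the plane. In higher dimensions, Du and Zhang \cite{DZ} proved that $\beta_d(\alpha)\ge(d-1)\alpha/d$ for $\alpha\ge d/2$.

Other examples come from integer points on spheres. Following work of Iosevich and Rudnev \cite{IR}, Luc\`a and Rogers \cite{LR} obtained
\begin{equation}\label{eq:LR}
 \beta_d(\alpha)\le\alpha-1+\frac{2(d-\alpha)}d\qquad(d/2\le\alpha<d),
\end{equation}
which improves on \eqref{eq:knapp} when $d\ge5$ and $\alpha>d/2$. Du \cite{Du} combined the two kinds of example and found further improvements for $d\ge4$ and $\alpha>d/2$. For the sphere in $\R^3$, none of these constructions does better than \eqref{eq:knapp}. This leaves the following question.

\begin{question}[Sharpness of the Knapp example]\label{q:three}
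Is $\beta_3(\alpha)=(\alpha+1)/2$ for all $1\le\alpha<3$?
\end{question}

Much of the interest in $\beta_d$ comes from \emph{Mattila's criterion} \cite{Mattila,Wolff}: if $\beta_d(\alpha)>d-\alpha$, then every compact subset of $\R^d$ of Hausdorff dimension greater than $\alpha$ has a distance set of positive measure. Falconer's conjectured threshold $d/2$ would therefore follow from the identity $\beta_d(d/2)=d/2$. The Knapp example rules out this identity for $d=2,3$. For $d\ge4$ it is consistent with all the examples above.

\begin{question}[Decay at Falconer's threshold]\label{q:four}
For $d\ge4$, is $\beta_d(d/2)=d/2$?
\end{question}

Both questions are specific to the sphere. The paraboloid contains more integer points, and for it the corresponding statements are known to be false \cite{BBCRV,Du}.

\medskip
\noindent\textbf{Failure of the predicted decay.}
We answer Question~\ref{q:three}, and the case $d=4$ of Question~\ref{q:four}, in the negative.

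\begin{theorem}\label{thm:main}
There is an absolute constant $0<\kappa<1/2$ such that, for $d\in\{3,4\}$, $0<\alpha<d$ and $R\gg_\alpha1$,
\[
 \Cc_{d,\alpha}(R)\gtrsim
 R^{-\frac{d-2+\max\{\alpha,2\}}2+\kappa\min\{1,\,d-\alpha\}}.
\]
In particular:
\begin{enumerate}[label=(\roman*)]
\item $\beta_3(\alpha)<(\alpha+1)/2$ whenever $2-2\kappa<\alpha<3$.
\item $\beta_4(2)\le2-\kappa$, and $\beta_4(\alpha)<4-\alpha$ whenever $\alpha<2+2\kappa/3$.
\end{enumerate}
\end{theorem}

The same examples apply to a question about the Helmholtz operator. For $1\le p\le d/2$, the \emph{Fefferman--Phong norm} of a weight $V\ge0$ is
\[
 \|V\|_{F_p}=\sup_{x\in\R^d,\ r>0}r^{2-d/p}\|V\|_{L^p(B_r(x))}.
\]
For $d\ge3$ and $p>(d-1)/2$, the work of Chanillo and Sawyer \cite{CS} and of Chiarenza and Ruiz \cite{CR} gives
\begin{align}
 \sup_{\zeta\notin[0,\infty)}\bigl\|V^{1/2}(-\Delta-\zeta)^{-1}V^{1/2}\bigr\|_{L^2\to L^2}
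 &\lesssim_{d,p}\|V\|_{F_p},\label{eq:resolvent}\\
 \int_{\R^d}|\widehat{g\,\mathrm d\sigma}|^2\,V
 &\lesssim_{d,p}\|V\|_{F_p}\|g\|_{L^2(\Sph^{d-1})}^2.\label{eq:extension}
\end{align}
In $\R^3$ this covers every $p>1$. For $d\ge5$, the bound \eqref{eq:LR} gives $\beta_d(d-2)<d-2$, which is a power-type obstruction at $p=1$. Dimension four is the borderline case.

\begin{cor}\label{cor:FP}
There is $p_0>1$ such that, for $1\le p<p_0$, neither \eqref{eq:resolvent} nor \eqref{eq:extension} holds uniformly over nonnegative $V\in C_c(\R^4)$.
\end{cor}

We use the method by which Cairo, Fenves, Kova\v c, Oliveira, Zakharov and Zhang \cite{MT} disproved the local Mizohata--Takeuchi conjecture. One starts from a seed with an arbitrarily large gain, takes a high tensor power, realises it in a number field, and projects to a single embedding. The form of our weight is also taken from \cite{MT}. This use of number fields goes back to OpenAI's disproof of the unit distance conjecture, described in \cite{Alon,Sawin}, and to the disproof of the real sum-product conjecture \cite{BSSZ}.

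Planar sets of the kind we need are implicit in the unit distance constructions, and we claim no novelty for their existence. We give a direct construction because we need quantitative separation. Placing an arithmetic pattern in a thin slab is an idea of Bourgain \cite{Bourgain}, developed for spherical averages by Du \cite{Du}. The new point is that number fields make this idea effective on a great circle, where ordinary integer points are too scarce to give a power.

\medskip
\noindent\textbf{Outline of the paper.}
Section~\ref{sec:outline} explains the construction informally. Section~\ref{sec:transfer} turns a planar set with many popular unit differences into a measure with large spherical averages. Section~\ref{sec:arithmetic} constructs such sets, and Section~\ref{sec:main} proves the results above. The standard facts about number fields and lattices that we use are listed in Appendix~\ref{app}.

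\medskip
\noindent\textbf{Notation.}
The relation $X\lesssim Y$ means that $X\le CY$, where $C$ depends only on the parameters shown as subscripts. The condition $R\gg_\alpha1$ means that $R$ is sufficiently large in terms of $\alpha$. A set is \emph{$\delta$-separated} if its distinct points are at distance at least $\delta$, and $\#P$ is the number of elements of $P$. From now on $d\in\{3,4\}$ unless stated otherwise.

\section{Outline of the argument}\label{sec:outline}

This section is motivation only. Steps (1)--(3) concern the analysis and Steps (4)--(7) the arithmetic. We rescale so that the measure lives in a ball of radius about $R$ and its Fourier transform is tested on the unit sphere.

\begin{enumerate}[label=(\arabic*),itemsep=6pt]
\item \underline{\emph{A slab with room to spare.}}
For $\alpha\ge2$, Lebesgue measure on the $R^{1/2}$-neighbourhood of a two-dimensional disc of radius $R$ already attains the exponent $(d-2+\alpha)/2$. Its Fourier transform is concentrated near the origin, but a modulation moves it to a patch of the sphere. The constant $c_\alpha$ is determined by balls of radius $R^{1/2}$, so mass can be rearranged at much smaller scales without changing it.

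\item \underline{\emph{Modulating the slab.}}
We multiply by $|\sum_{b\in P}e(b\cdot y)|^2/\#P$, where $P\subseteq\R^2$ is finite and well separated. Each unit vector in $P-P$ then contributes a patch along a great circle. The total gain is the quantity $G(P)$ in \eqref{eq:G}.

\item \underline{\emph{Why we need the circle itself.}}
The proof in \cite{MT} passes to a short arc and replaces it by a parabola. To accuracy $R^{-1}$, this is possible for circular arcs of length $O(R^{-1/4})$. The resulting pattern does not vary in the normal direction below the scale $R^{1/2}$, so it cannot use the room found in Step (1). We need points lying on the circle exactly.

\item \underline{\emph{The seed.}}
The hyperbola $xy=1$ has infinite invariant length. Concretely, the region $|xy|\le1$ contains the $m$ rectangles $|x|\le2^j$, $|y|\le2^{-j}$, with $1\le j\le m$. They have equal areas and overlap very little.

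\item \underline{\emph{Tensor powers inside a number field.}}
Let $K$ be totally real of degree $k$ and contain $\sqrt2$. The form $a^2+\sqrt2\,b^2$ is definite in half of the embeddings of $K$ and indefinite in the other half. We place one seed in each indefinite embedding, obtaining $m^{k/2}$ boxes.

\item \underline{\emph{Enlarging and intersecting.}}
After a dilation depending only on the root discriminant $D$, each box contains a nonzero point of $\Oc_K^2$. The overlaps of the boxes and the number of values of the form cost only $O_D(1)^k$. For large fixed $m$, some value is therefore taken exponentially often.

\item \underline{\emph{Projection to the plane.}}
In a definite embedding, these points lie on one circle. The field norm shows that the projected points are $C^{-k}$-separated. We may take $k$ comparable to $\log R$, which makes the gain a power of $R$.
\end{enumerate}

\section{A transfer argument}\label{sec:transfer}

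For a finite nonempty set $P\subseteq\R^2$, let $n_P(z)=\#\{(b,b')\in P^2:b-b'=z\}$ and
\begin{equation}\label{eq:G}
 G(P)=\sum_{z\in\R^2,\ |z|=1}\left(\frac{n_P(z)}{\#P}\right)^2.
\end{equation}

\begin{prop}\label{prop:transfer}
Let $0<\alpha<d$, $s=\max\{\alpha,2\}$ and $H\ge1$. Suppose that $P\subseteq\R^2$ is nonempty and $H^{-1}$-separated, with $\#P\le H$. If $R\ge H^{2+2/(d-s)}$, then
\[
 \Cc_{d,\alpha}(2R)\gtrsim G(P)\,R^{-(d-2+s)/2}.
\]
\end{prop}

We assume these hypotheses throughout the section. Write $x=(y,u)\in\R^2\times\R^{d-2}$, and let $\chi(t)=\max\{1-|t|,0\}$. Its Fourier transform is $\widehat\chi(t)=(\sin(\pi t)/(\pi t))^2$, which is nonnegative and is at least $4/\pi^2$ for $|t|\le1/2$. Set
\[
 w(y)=\frac1{\#P}\Bigl|\sum_{b\in P}e(b\cdot y)\Bigr|^2
     =\sum_z\frac{n_P(z)}{\#P}\,e(z\cdot y)
\]
and
\begin{equation}\label{eq:V}
 V(y,u)=w(y)\,\chi(y_1/R)\,\chi(y_2/R)\prod_{j=1}^{d-2}\chi(u_j/R^{1/2}),
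 \qquad M=R^{(d+2)/2}.
\end{equation}
Then $V$ is continuous, $0\le V\le H$, and $V$ vanishes outside $B_{2R}(0)$.

\begin{lemma}\label{lem:average}
We have $\widehat V\ge0$ and
\[
 \int_{\Sph^{d-1}}|\widehat V|^2\dd\sigma\gtrsim G(P)\,M^2R^{-d/2}.
\]
\end{lemma}

\begin{proof}
Taking the Fourier transform in \eqref{eq:V} gives
\[
 \widehat V=M\sum_z\frac{n_P(z)}{\#P}\,\Phi_z,\qquad
 \Phi_z(\xi,\eta)=\prod_{i=1}^2\widehat\chi\bigl(R(\xi_i-z_i)\bigr)
 \prod_{j=1}^{d-2}\widehat\chi(R^{1/2}\eta_j).
\]
All the terms are nonnegative. Hence $\widehat V\ge0$ and
\[
 |\widehat V|^2\ge M^2\sum_{|z|=1}\left(\frac{n_P(z)}{\#P}\right)^2\Phi_z^2.
\]
It remains to show that $\int\Phi_z^2\dd\sigma\gtrsim R^{-d/2}$ for each $z=(\cos\phi_0,\sin\phi_0)$. Parametrise the sphere by
\[
 (\xi,\eta)=\bigl(\sqrt{1-|\eta|^2}\,(\cos\phi,\sin\phi),\ \eta\bigr).
\]
In these coordinates $\mathrm d\sigma=\mathrm d\phi\dd\eta$. The patch on which $|\phi-\phi_0|\le1/(4R)$ and $|\eta|\le1/(2R^{1/2})$ therefore has measure $\gtrsim R^{-1-(d-2)/2}=R^{-d/2}$. On this patch,
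\[
 |\xi-z|\le|\phi-\phi_0|+|\eta|^2\le\frac1{2R},
\]
so each factor of $\Phi_z$ is at least $4/\pi^2$.
\end{proof}

Next we check that the modulation does not worsen the growth of the measure on balls.

\begin{lemma}\label{lem:balls}
We have $\int V\lesssim M$, and for all $x\in\R^d$ and $r>0$,
\[
 \int_{B_r(x)}V\lesssim R^{(d-s)/2}\,r^s.
\]
\end{lemma}

\begin{proof}
Fix a nonnegative Schwartz function $\psi$ on $\R^2$ such that $\psi\ge1$ on the unit disc and $\widehat\psi$ is supported in the open unit disc. Let $r\ge H$ and $y_0\in\R^2$. Every nonzero $z\in P-P$ satisfies $|rz|\ge1$. Thus only the constant term of $w$, which equals $1$, contributes to
\[
 \int_{\R^2}w(y)\,\psi\Bigl(\frac{y-y_0}r\Bigr)\dd y=r^2\,\widehat\psi(0).
\]
Integrating also in $u$, we obtain
\begin{equation}\label{eq:largeballs}
 \int_{B_r(x)}V\lesssim r^2\min\{r,R^{1/2}\}^{d-2}\qquad(r\ge H).
\end{equation}
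The case $x=0$, $r=2R$ gives $\int V\lesssim M$. Since $2\le s<d$, we have
\[
 \min\{r,R^{1/2}\}^{d-2}\le r^{s-2}R^{(d-s)/2},
\]
so \eqref{eq:largeballs} also gives the second assertion for $r\ge H$. For $r<H$, the bound $V\le H$ and the hypothesis on $R$ give
\[
 \int_{B_r(x)}V\lesssim Hr^d\le H^{1+d-s}r^s\le R^{(d-s)/2}r^s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Define a measure on the closed unit ball by
\begin{equation}\label{eq:mu}
 \mu(E)=\frac1M\int_{2R\cdot E}V.
\end{equation}
Then $\widehat\mu(2R\omega)=\widehat V(\omega)/M$, so Lemma~\ref{lem:average} yields
\[
 \int_{\Sph^{d-1}}|\widehat\mu(2R\omega)|^2\dd\sigma(\omega)\gtrsim G(P)R^{-d/2}.
\]
By Lemma~\ref{lem:balls},
\[
 \|\mu\|\lesssim1,\qquad c_s(\mu)\lesssim M^{-1}R^{(d-s)/2+s}=R^{(s-2)/2}.
\]
Treating radii $r\le1$ and $r>1$ separately shows that $c_\alpha(\mu)\le\max\{c_s(\mu),\|\mu\|\}$. Hence $\|\mu\|c_\alpha(\mu)\lesssim R^{(s-2)/2}$, and the proposition follows.
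\end{proof}

\section{Arithmetic amplification}\label{sec:arithmetic}

We now construct the planar sets required by Proposition~\ref{prop:transfer}.

\begin{prop}\label{prop:amplification}
There is an absolute constant $0<\kappa_0<1$ such that, for every $H\gg1$, there is a nonempty $H^{-1}$-separated set $P\subseteq\R^2$ with
\[
 \#P\le H\qquad\text{and}\qquad G(P)\ge H^{\kappa_0}.
\]
\end{prop}

\subsection{The lattice}

The only deep input is the following theorem of Martinet \cite{Martinet}; see also \cite[Lemma~4.2]{MT}. There is a constant $D_0$ such that, for every sufficiently large $j$, some totally real field of degree $2^j$ has root discriminant at most $D_0$.

\begin{lemma}\label{lem:fields}
There is an absolute constant $D\ge1$ with the following property. For every $T\gg1$, there is a totally real field $K$ of degree $k\in(T/4,T]$ that contains a square root of $2$ and satisfies $\disc K\le D^k$.
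\end{lemma}

\begin{proof}
Take one of Martinet's fields with degree in $(T/4,T/2]$ and adjoin a square root of $2$. The resulting field is totally real, and its degree is at most twice as large. By \ref{fact:disc}, its root discriminant is at most $D=\sqrt8\,D_0$.
\end{proof}

Fix such a field $K$ and an element $\theta\in\Oc_K$ with $\theta^2=2$. Order the embeddings $\tau_1,\dots,\tau_k\colon K\to\R$ so that $\tau_i(\theta)=\sqrt2$ for $i\le k/2$ and $\tau_i(\theta)=-\sqrt2$ for $i>k/2$. To $z=(a,b)\in\Oc_K^2$ associate the algebraic integer
\[
 q(z)=a^2+\theta b^2
\]
and the real coordinates
\[
 (x_i,y_i)=
 \begin{cases}
 \bigl(\tau_i(a),\ 2^{1/4}\tau_i(b)\bigr),&i\le k/2,\\[2pt]
 \bigl(\tau_i(a)+2^{1/4}\tau_i(b),\ \tau_i(a)-2^{1/4}\tau_i(b)\bigr),&i>k/2.
 \end{cases}
\]
These coordinates identify $\Oc_K^2$ with a lattice $\Lambda\subseteq\R^{2k}$. By \ref{fact:covolume}, its covolume is
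\begin{equation}\label{eq:covolume}
 2^{3k/4}\disc K\le\rho^{2k},\qquad\text{where }\rho=\sqrt{2D}.
\end{equation}
They have been chosen so that
\begin{equation}\label{eq:conjugates}
 \tau_i(q(z))=
 \begin{cases}
 x_i^2+y_i^2,&i\le k/2,\\
 x_iy_i,&i>k/2.
 \end{cases}
\end{equation}
Since $\tau_1$ is injective, the case $i=1$ shows that $q(z)\ne0$ for $z\ne0$. Thus \ref{fact:norm} gives
\begin{equation}\label{eq:norm}
 \prod_{i=1}^k|\tau_i(q(z))|\ge1\qquad(z\in\Lambda\setminus\{0\}).
\end{equation}

\subsection{The seed and its powers}

Fix an integer $m$ with
\begin{equation}\label{eq:m}
 \sqrt m\ge5120\rho^4,
\end{equation}
and put $X=2^m\rho$. Neither number depends on $K$. The seed consists of the rectangles
\[
 U_j=[-2^j\rho,2^j\rho]\times[-2^{-j}\rho,2^{-j}\rho],\qquad1\le j\le m.
\]
For $\jb=(j_i)_{k/2<i\le k}\in\{1,\dots,m\}^{k/2}$, form the product box
\[
 Q_\jb=\prod_{i\le k/2}[-\rho,\rho]^2\times\prod_{i>k/2}U_{j_i}\ \subseteq\ [-X,X]^{2k}.
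\]
Each $Q_\jb$ has volume $(2\rho)^{2k}$. By \eqref{eq:conjugates},
\begin{equation}\label{eq:smallvalues}
 |\tau_i(q(z))|\le2\rho^2\qquad(z\in\Lambda\cap Q_\jb,\ 1\le i\le k).
\end{equation}
It is essential that this bound and the next one do not depend on $m$.

\begin{lemma}\label{lem:overlap}
A nonzero point of $\Lambda$ lies in at most $(2\rho^2)^k$ of the boxes $Q_\jb$.
\end{lemma}

\begin{proof}
Suppose that $z\ne0$ lies in at least one box. For $i>k/2$ we have $0<|x_iy_i|\le\rho^2$, and $(x_i,y_i)\in U_j$ exactly when
\[
 |x_i|/\rho\le2^j\le\rho/|y_i|.
\]
The number of such $j$ is at most
\[
 1+\log_2\frac{\rho^2}{|x_iy_i|}\le\frac{2\rho^2}{|\tau_i(q(z))|},
\]
because $1+\log_2t\le2t$ for $t\ge1$. For $i\le k/2$, the expression on the right is at least $1$, by \eqref{eq:smallvalues}. The number of boxes containing $z$ is therefore at most
\[
 \prod_{i=1}^k\frac{2\rho^2}{|\tau_i(q(z))|}\le(2\rho^2)^k,
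\]
where we used \eqref{eq:norm}.
\end{proof}

\subsection{Intersecting the product with the lattice}

\begin{lemma}\label{lem:conic}
There are a nonzero $t\in\Oc_K$ and a set $\Ac\subseteq\Lambda\cap[-X,X]^{2k}$ such that $0<\tau_1(t)\le2\rho^2$, $q(z)=t$ for all $z\in\Ac$, and $\#\Ac\ge512^k$.
\end{lemma}

\begin{proof}
By \eqref{eq:covolume} and Minkowski's theorem \ref{fact:minkowski}, each of the $m^{k/2}$ boxes $Q_\jb$ contains a nonzero lattice point. By Lemma~\ref{lem:overlap}, their union contains at least $m^{k/2}(2\rho^2)^{-k}$ distinct nonzero lattice points.

At each of these points, $q$ is an algebraic integer whose conjugates lie in $[-2\rho^2,2\rho^2]$. By \ref{fact:norm} and \ref{fact:packing}, there are at most $(4\rho^2+1)^k\le(5\rho^2)^k$ such elements of $\Oc_K$. Some value $t$ is thus taken at least
\[
 \left(\frac{\sqrt m}{10\rho^4}\right)^k\ge512^k
\]
times, by \eqref{eq:m}. The bounds on $\tau_1(t)$ follow from \eqref{eq:conjugates}, \eqref{eq:norm} and \eqref{eq:smallvalues}.
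\end{proof}

Every element of $\Ac$ is a popular difference in the set
\[
 \Pc=\Lambda\cap[-2X,2X]^{2k}.
\]

\begin{lemma}\label{lem:popular}
We have $\#\Pc\le(9X)^{2k}$. Moreover, each $z\in\Ac$ has at least $16^{-k}\#\Pc$ representations as a difference of two points of $\Pc$.
\end{lemma}

\begin{proof}
By \eqref{eq:conjugates}, $|\tau_i(q(z))|\le2\|z\|_\infty^2$ for all $z\in\Lambda$. Together with \eqref{eq:norm}, this shows that $\Lambda$ is $1/2$-separated in the supremum norm. Hence \ref{fact:packing} gives $\#\Pc\le(8X+1)^{2k}\le(9X)^{2k}$.

Let $\Pc_0=\Lambda\cap[-X,X]^{2k}$. Cover $[-2X,2X]^{2k}$ by $4^{2k}$ closed cubes of side $X$. If one of these cubes contains a lattice point, then subtracting that point maps all its lattice points injectively into $\Pc_0$. Thus $\#\Pc\le16^k\#\Pc_0$. Finally, for $z\in\Ac$ and $v\in\Pc_0$, both $v$ and $v+z$ belong to $\Pc$. This gives $\#\Pc_0$ representations of $z$.
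\end{proof}

\subsection{Completing the proof}

With $t$ as in Lemma~\ref{lem:conic}, define the additive map
\[
 \pi\colon\Lambda\to\R^2,\qquad\pi(z)=\frac{(x_1,y_1)}{\sqrt{\tau_1(t)}}.
\]
It is injective, and
\begin{equation}\label{eq:length}
 |\pi(z)|^2=\frac{\tau_1(q(z))}{\tau_1(t)}.
\end{equation}
In particular, $\pi(\Ac)$ lies on the unit circle. Put $C=81X^2$.

\begin{lemma}\label{lem:gaps}
The set $\pi(\Pc)$ is $C^{-k}$-separated.
\end{lemma}

\begin{proof}
Let $z\in\Pc-\Pc$ be nonzero. Then $\|z\|_\infty\le4X$, so $|\tau_i(q(z))|\le32X^2$ for every $i$. By \eqref{eq:norm}, it follows that $\tau_1(q(z))\ge(32X^2)^{-(k-1)}$. Since $\tau_1(t)\le2\rho^2\le32X^2$, equation \eqref{eq:length} gives
\[
 |\pi(z)|\ge(32X^2)^{-k/2}\ge C^{-k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amplification}]
The constant $C$ is absolute. Given $H\gg1$, apply Lemma~\ref{lem:fields} with $T=\log H/\log C$, and let $P=\pi(\Pc)$. Since $C^k\le H$, Lemmas~\ref{lem:popular} and~\ref{lem:gaps} show that $\#P\le H$ and that $P$ is $H^{-1}$-separated.

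By Lemmas~\ref{lem:conic} and~\ref{lem:popular}, there are at least $512^k$ distinct unit vectors $z$ with $n_P(z)\ge16^{-k}\#P$. Therefore
\[
 G(P)\ge512^k\cdot256^{-k}=2^k\ge2^{T/4}=H^{\kappa_0},
 \qquad\kappa_0=\frac{\log2}{4\log C}.\qedhere
\]
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:FP}}\label{sec:main}

Set $\kappa=\kappa_0/4$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s=\max\{\alpha,2\}$ and $\gamma=\min\{1,d-\alpha\}$. Then $d-s\ge\gamma$, so $2+2/(d-s)\le4/\gamma$. For $R\gg_\alpha1$, take $P$ from Proposition~\ref{prop:amplification} with $H=R^{\gamma/4}$. The hypotheses of Proposition~\ref{prop:transfer} hold, and we obtain
\[
 \Cc_{d,\alpha}(2R)\gtrsim R^{-(d-2+s)/2+\kappa\gamma}.
\]
Replacing $R$ by $R/2$ proves the main estimate.

For $d=3$, it gives $\beta_3(\alpha)\le(\alpha+1)/2-\kappa(3-\alpha)$ when $2\le\alpha<3$, and $\beta_3(\alpha)\le3/2-\kappa$ when $\alpha\le2$. These bounds imply (i). For $d=4$, it gives $\beta_4(\alpha)\le2-\kappa$ when $\alpha\le2$, and $\beta_4(\alpha)\le1+\alpha/2-\kappa$ when $2\le\alpha\le3$. These imply (ii).
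\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FP}]
Let $d=4$ and $1\le p\le2$. We first show that either of \eqref{eq:resolvent} and \eqref{eq:extension} would imply
\begin{equation}\label{eq:test}
 \int_{\Sph^3}|\widehat V|^2\dd\sigma\lesssim_p\|V\|_{F_p}\int V
\end{equation}
for all nonnegative $V\in C_c(\R^4)$.

In \eqref{eq:extension}, take $g$ to be the restriction of $\overline{\widehat V}$ to the sphere. Then $\|g\|_2^2=\int V\,\widehat{g\,\mathrm d\sigma}$, and Cauchy--Schwarz gives \eqref{eq:test}. In \eqref{eq:resolvent}, take $\zeta=4\pi^2+i\varepsilon$ and test the operator against $V^{1/2}$ on both sides. The imaginary part of the resulting inner product is
\[
 \int_{\R^4}\frac{\varepsilon\,|\widehat V(\xi)|^2}{16\pi^4(|\xi|^2-1)^2+\varepsilon^2}\dd\xi.
\]
As $\varepsilon\downarrow0$, this tends to $(8\pi)^{-1}\int_{\Sph^3}|\widehat V|^2\dd\sigma$, which again gives \eqref{eq:test}.

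Now let $R\gg1$ and $H=R^{1/4}$. Take $P$ from Proposition~\ref{prop:amplification} and $V$ from \eqref{eq:V}. Lemmas~\ref{lem:average} and~\ref{lem:balls}, with $s=2$ and $M=R^3$, give
\[
 \int_{\Sph^3}|\widehat V|^2\dd\sigma\gtrsim R^{4+\kappa},\qquad
 \int V\lesssim R^3,\qquad
 \int_{B_r(x)}V\lesssim R\min\{r,R\}^2.
\]
Since $V\le R$, we have $V^p\le R^{p-1}V$, and so
\[
 \|V\|_{F_p}\lesssim R\,\sup_{r>0}\,r^{2-4/p}\min\{r,R\}^{2/p}=R^{3-2/p}.
\]
Thus \eqref{eq:test} would force $R^\kappa\lesssim_pR^{2-2/p}$ for all large $R$. This is false when $p<p_0=2/(2-\kappa)$.
\end{proof}

\begin{rmk}
For $\alpha=2$, the loss is exhibited by a single measure. Let $\mu_j$ be the measure \eqref{eq:mu} used in the proof of Theorem~\ref{thm:main} with $R=2^j$, and put $\mu=\sum_{j\ge j_0}j^{-2}\mu_j$ for a large $j_0$. Then $c_2(\mu)<\infty$. Each $\widehat{\mu_j}$ is nonnegative, so
\[
 \int_{\Sph^{d-1}}|\widehat\mu(2^{j+1}\omega)|^2\dd\sigma(\omega)
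 \gtrsim j^{-4}\,2^{j(\kappa-d/2)}\qquad(j\ge j_0).
\]
\end{rmk}

Our constant $\kappa$ is effective but very small, and we do not determine the true exponents. Together with \cite{DZ}, Theorem~\ref{thm:main} gives
\[
 \frac43\le\beta_3(2)\le\frac32-\kappa,\qquad
 \frac32\le\beta_4(2)\le2-\kappa.
\]
We also leave Question~\ref{q:four} open for $d\ge5$. There the exponent $(d-2+\alpha)/2$ of the slab exceeds $\alpha$ by at least $1/4$ when $\alpha=d/2$, and our gain is too small to close that gap.

\appendix
\section{Number fields and lattices}\label{app}

Let $K$ be a totally real field of degree $k$, with ring of integers $\Oc_K$ and embeddings $\tau_1,\dots,\tau_k$. Its root discriminant is $(\disc K)^{1/k}$. We use the following facts; see \cite[Chapter~I]{Neukirch} for the number-theoretic background.

\begin{enumerate}[label=(A\arabic*),itemsep=4pt]
\item\label{fact:covolume}
The map $a\mapsto(\tau_1(a),\dots,\tau_k(a))$ sends $\Oc_K$ onto a lattice in $\R^k$ of covolume $(\disc K)^{1/2}$.

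\item\label{fact:norm}
For nonzero $a\in\Oc_K$, the norm $\prod_i\tau_i(a)$ is a nonzero integer. In particular, the lattice in \ref{fact:covolume} is $1$-separated in the supremum norm.

\item\label{fact:disc}
If $K$ contains no square root of $2$, then the order $\Oc_K[\sqrt2]$ has discriminant $8^k(\disc K)^2$, and this is a multiple of $\disc K(\sqrt2)$. Hence adjoining $\sqrt2$ multiplies the root discriminant by at most $\sqrt8$.

\item\label{fact:minkowski}
(Minkowski's theorem.) Let $\Lambda\subseteq\R^n$ be a lattice of covolume $v$. Every compact convex set that is symmetric about the origin and has volume at least $2^nv$ contains a nonzero point of $\Lambda$.

\item\label{fact:packing}
A subset of $[-L,L]^n$ that is $\delta$-separated in the supremum norm has at most $(2L/\delta+1)^n$ elements. Indeed, the open cubes of side $\delta$ centred at its points are disjoint and lie in a cube of side $2L+\delta$.
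\end{enumerate}

\end{document}
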